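\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1} \, \partial\bar{\partial}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rmax}{rmax}

\begin{document}

\title{Hodge theory for singular K\"ahler-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the $L^2$ harmonic forms of a singular K\"ahler-Einstein metric on a compact klt pair compute intersection cohomology and decompose by type, and that the Hodge Laplacian has discrete spectrum. The proof needs no asymptotic model for the metric. It rests on a Stokes theorem for arbitrary K\"ahler currents which are smooth off an analytic set, and on an estimate which controls the Hodge Laplacian by the oscillation of the K\"ahler potential.
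\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\omega_0)$ be a compact K\"ahler space, reduced and of pure dimension $n \geq 1$, and let $\Sigma$ be a nowhere dense analytic subset containing the singular locus. A K\"ahler metric
\[\omega = \omega_0 + \ddb u\]
on $M \setminus \Sigma$ will be called \textit{admissible} if $u$ is smooth and bounded on $M \setminus \Sigma$ and $\omega \geq a \, \omega_0$ for some constant $a>0$. The Ricci flat edge metrics of S.~Brendle \cite{Brendle} are of this kind, with $M$ and $\Sigma$ smooth.

More generally, suppose that $M$ is normal, that $E$ is an effective $\mathbb{Q}$-divisor for which $(M,E)$ is Kawamata log terminal (klt), and that $\Sigma$ is the union of the singular locus and the support of $E$. A singular K\"ahler-Einstein metric on $(M,E)$, in the sense of \cite{EGZ} and \cite{BBEGZ}, is a solution of $\text{\rm Ric}_\omega = \mu \, \omega + [E]$ with bounded potential. For instance, if $K_M+E$ is torsion, then every K\"ahler class contains a Ricci flat one. Singular K\"ahler-Einstein metrics are admissible by \cite{CCHSTT}, Theorem 1.1, and their potentials are continuous by \cite{Cho-Choi}.

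Let $d_{\max}$ be the exterior derivative on the space of all forms $v$ on $M \setminus \Sigma$ with $v, dv \in L^2(\omega)$. Let $d_{\min}$ be the closure of $d$ on smooth forms with compact support in $M \setminus \Sigma$. We denote by $H_{(2)}^k$ the unreduced cohomology of $d_{\max}$, by $\Delta = d_{\max} d_{\max}^* + d_{\max}^* d_{\max}$ the Hodge Laplacian, and by $\mathcal{H}^k$ its kernel on $k$-forms.

\begin{theorem}
\label{main.theorem}
Let $\omega$ be a singular K\"ahler-Einstein metric on a compact K\"ahler klt pair $(M,E)$. Then the following statements hold:
\begin{itemize}
\item[(i)] We have $d_{\min} = d_{\max}$ in every degree.
\item[(ii)] There are canonical isomorphisms $\mathcal{H}^k \cong H_{(2)}^k \cong IH^k(M,\mathbb{C})$, where $IH$ is intersection cohomology with middle perversity.
\item[(iii)] We have $\mathcal{H}^k = \bigoplus_{p+q=k} \mathcal{H}^{p,q}$. For $k \leq n$, multiplication by $\omega^{n-k}$ is an isomorphism from $\mathcal{H}^k$ to $\mathcal{H}^{2n-k}$.
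\item[(iv)] The operator $\Delta$ has compact resolvent in every degree.
\end{itemize}
\end{theorem}

The Einstein equation enters only through the two results quoted above. What we prove is the following.

\begin{theorem}
\label{general.theorem}
Statements (i), (ii), and (iii) hold for every admissible metric. Statement (iv) holds if, in addition, $u$ extends to a continuous $\omega_0$-plurisubharmonic function on $M$.
\end{theorem}

The method also gives a quantitative result. For $1 \leq k \leq 2n$, let $\lambda_{k,1}(\omega) \leq \lambda_{k,2}(\omega) \leq \hdots$ be the min-max values of $\Delta$ on exact $k$-forms. When the spectrum is discrete, the positive eigenvalues on all $k$-forms are the numbers $\lambda_{k,j}$ together with the numbers $\lambda_{k+1,j}$.

\begin{theorem}
\label{eigenvalue.theorem}
If $\omega$ and $\omega' = \omega + \ddb \varphi$ are admissible and $\varphi$ is bounded, then
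\[\big | \lambda_{k,j}(\omega)^{-\frac{1}{2}} - \lambda_{k,j}(\omega')^{-\frac{1}{2}} \big | \leq C \, (\osc \varphi)^{\frac{1}{2}}\]
for all $k$ and $j$. The constant $C$ depends only on $n$.
\end{theorem}

This has content even when $\Sigma$ is empty. Combined with Ko\l odziej's estimate \cite{Kolodziej}, it gives a uniform spectral gap on forms of all degrees for the metrics in a fixed K\"ahler class whose volume densities are bounded in $L^p$, $p>1$. No assumption on the curvature is needed.

Brendle's construction relies on S.~Donaldson's linear theory \cite{Donaldson}, which starts from an explicit model cone. Such models are available for smooth and normal crossing divisors \cite{JMR}, \cite{Guenancia-Paun}. For metrics modelled on cones and edges, Hodge theory was developed by J.~Cheeger \cite{Cheeger} and by E.~Hunsicker and R.~Mazzeo \cite{Hunsicker-Mazzeo}. On a general klt pair, the metric has not been described even up to uniform equivalence. There is nevertheless a good theory of the Laplacian on functions; see \cite{GPSS}, and see \cite{GSS} for the RCD property. Those methods do not reach forms of higher degree, where there is no maximum principle and the Bochner formula involves the full curvature tensor.

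For the Fubini-Study metric, which corresponds to $u=0$, statements (ii) and (iii) go back to a conjecture of Cheeger, M.~Goresky, and R.~MacPherson \cite{CGM}. For isolated singularities, see \cite{Hsiang-Pati}, \cite{Ohsawa}, \cite{Pardon-Stern}, \cite{Grieser-Lesch}. We do not assume this case; it is treated along the way. For certain explicit complete metrics, the analogue of (ii) is due to L.~Saper \cite{Saper} and to J.~Shentu and C.~Zhao \cite{Shentu-Zhao}. We do not compare the decomposition in (iii) with M.~Saito's Hodge structure.

The argument runs as follows. Section \ref{known.results} fixes notation and lists the results that we quote.

In Section \ref{stokes}, we prove that $d_{\min} = d_{\max}$. We twist $d$ by $c \, d\log|g|$, where $g$ is a holomorphic function vanishing on $\Sigma$. The K\"ahler identities give resolvent bounds for $c$ in a complex sector, and these allow us to continue an integration by parts analytically from $c \leq -1$ to $c=0$.

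In Section \ref{variation}, we show that the $L^2$ norm of a form of low frequency is insensitive to small changes of the potential. This yields homotopy equivalences between the $L^2$ complexes of two metrics. They are uniformly bounded and move supports only a little.

In Section \ref{comparison}, we deduce that the local cohomology is the same for all admissible metrics. In Section \ref{background.metric}, we compute it for one convenient background metric.

Section \ref{eigenvalues} contains the proof of Theorem \ref{eigenvalue.theorem}, and Section \ref{proof.of.main.theorem} that of Theorems \ref{main.theorem} and \ref{general.theorem}.

\section{Known results on Hilbert complexes and stratifications}

\label{known.results}

Let $N$ be a K\"ahler manifold. Forms are complex valued, and inner products are linear in the first variable. A test form is a smooth form with compact support in $N$. We write $\delta$ for the formal adjoint of $d$, $L$ for multiplication by the K\"ahler form, and $\Lambda$ for the adjoint of $L$.

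The following facts can be found in \cite{Bruning-Lesch} and \cite{Cheeger}. We have $d_{\max}^* = \delta_{\min}$ and $d_{\min}^* = \delta_{\max}$. The Laplacian $\Delta_{\max}$ of $d_{\max}$ is self-adjoint, and its form domain is
\[Q_{\max} = \dom d_{\max} \cap \dom \delta_{\min}.\]
The Hodge star maps $Q_{\max}$ onto $Q_{\min} = \dom d_{\min} \cap \dom \delta_{\max}$. If the cohomology of $d_{\max}$ has finite dimension, then $d_{\max}$ has closed range and every class has a unique harmonic representative. Bi-Lipschitz maps preserve the domains of $d_{\min}$ and $d_{\max}$.

We say that $N$ has the \textit{Stokes property} if $d_{\min} = d_{\max}$. In that case we drop the subscripts. Then $\int_N d(v \wedge w) = 0$ for all $v,w \in \dom d$, the operator $D = d+\delta$ is self-adjoint on $\dom d \cap \dom \delta$, and $D^2 = \Delta$. Complete manifolds have the Stokes property, and on them $D$ and $\Delta$ are essentially self-adjoint on test forms \cite{Chernoff}.

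We will use the homotopy formula on a Riemannian product $Y \times I$, where $I$ is an interval with coordinate $s$. Let $\chi \in C_c^\infty(I)$ have integral $1$. For $v = v_1 + ds \wedge v_2$, put
\[Pv = \int \chi(a) \, v_1(a) \, da, \qquad Kv = \int \chi(a) \int_a^s v_2(s') \, ds' \, da.\]
If $v$ and $dv$ are square integrable over $Y \times I'$ for every compact $I' \subset I$, then
\begin{equation}
\label{homotopy}
v = Pv + dKv + Kdv.
\end{equation}

Now let $M$ be a reduced complex space of pure dimension $n$, not necessarily compact, and let $\Sigma$ be as above. A K\"ahler metric $\omega$ on $M \setminus \Sigma$ is \textit{locally admissible} if, near each point of $M$ and in a local embedding into $\mathbb{C}^m$, it has a bounded potential and dominates a positive multiple of the Euclidean metric. For an open set $W \subset M$, we write $L^2(W)$ for the square integrable forms on $W \setminus \Sigma$. We let $\LL_\omega(W)$ be the complex of forms $v$ such that $v,dv \in L^2(V)$ for all $V \Subset W$. Smooth functions on $\mathbb{C}^m$ act on $\LL_\omega$, so this is a complex of fine sheaves on $M$. On $M \setminus \Sigma$ it resolves the constant sheaf.

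Let $\IC$ be the intersection complex of $M$, normalized to equal $\mathbb{C}$ on $M \setminus \Sigma$. We write $B_\rho(x)$ for the intersection of $M$ with a Euclidean ball.

\begin{theorem}[M.~Goresky, R.~MacPherson \cite{Goresky-MacPherson}]
\label{axioms}
Fix a Whitney stratification of $M$ compatible with $\Sigma$. Up to a unique isomorphism in the derived category extending the identity on $M \setminus \Sigma$, the complex $\IC$ is the only bounded complex $\mathscr{K}$ with the following properties:
\begin{itemize}
\item It restricts to $\mathbb{C}$ on $M \setminus \Sigma$, and its cohomology sheaves are locally constant of finite rank on each stratum.
\item If $x$ lies in a stratum of complex dimension $l<n$ and $\rho$ is small, then $H^k(B_\rho(x),\mathscr{K}) = 0$ for $k \geq n-l$, and $H_c^k(B_\rho(x),\mathscr{K}) = 0$ for $k \leq n+l$.
\end{itemize}
The complex $\IC$ is a topological invariant, and is compatible with taking the product with $\mathbb{R}$. If $n \geq 1$ and $\iota$ is the inclusion of the complement of a point, then $\IC = \tau_{\leq n-1} R\iota_* \iota^* \IC$.
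\end{theorem}

For any complex with the first property, the groups $H^k(B_\rho(x),\mathscr{K})$ and $H_c^k(B_\rho(x),\mathscr{K})$ do not depend on $\rho$ for small $\rho$. Also, the map $H^k(W,\mathscr{K}) \to H^k(V,\mathscr{K})$ has finite rank whenever $V \Subset W$.

A vector field is called stratified if it is tangent to the strata. In the next theorem, the first property is in the form given in \cite{Parusinski}, Proposition 1.5.

\begin{theorem}[T.~Mostowski \cite{Mostowski}]
\label{lipschitz}
A germ $M \subset \mathbb{C}^m$ of pure dimension $n$ has a Whitney stratification, with analytic skeleta $M = M^n \supset M^{n-1} \supset \hdots$, such that:
\begin{itemize}
\item If $M^{j-1} \subset Z \subset M^j$, then every stratified vector field on $Z$ with Lipschitz constant $A$, and bounded by $A$ on the lowest stratum, extends to a stratified vector field on $M^j$ with Lipschitz constant $CA$.
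\item A point in a stratum of dimension $l$ has a neighborhood which is bi-Lipschitz equivalent, preserving strata, to $M' \times (-1,1)^{2l}$. Here $M'$ is a transversal slice, of pure dimension $n-l$.
\end{itemize}
\end{theorem}

Local arguments will be carried out in a \textit{chart}. By this we mean an embedding of an open subset of $M$ as a closed analytic subset of a neighborhood of the closed unit ball in $\mathbb{C}^m$, together with a holomorphic function $g$ on that neighborhood. We require that $|g|<1$, that $g$ vanishes on $\Sigma$, and that $\{g=0\}$ is nowhere dense in $M$. Every point is the center of arbitrarily small charts. In a chart, we put
\[U = M \cap \{|z|<1\}, \qquad N = U \setminus \{g=0\},\]
\[t = \log|g|, \qquad \Omega = -\ddb \log(1-|z|^2).\]
The function $t$ is negative and pluriharmonic on $N$. The metric $\Omega$ is complete on the ball, and it dominates the Euclidean metric.

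Finally, $\rmax(x,y)$ denotes a regularized maximum. It is smooth, convex, nondecreasing, commutes with the addition of constants, and equals $\max(x,y)$ when $|x-y| \geq 1$.

\section{The $L^2$ Stokes theorem}

\label{stokes}

Nothing is assumed about K\"ahler potentials in this section.

\begin{proposition}
\label{local.stokes}
In a chart, every K\"ahler metric $\omega \geq \Omega$ on $N$ has the Stokes property.
\end{proposition}

For $c \in \mathbb{C}$ and any K\"ahler metric on $N$, define
\[d_c = d + c \, dt \wedge, \qquad \delta_c = \delta + c \, (dt \wedge)^*, \qquad \Delta_c = d_c \delta_c + \delta_c d_c.\]
These operators are polynomials in $c$. We split them as $d_c = \Gamma + \Gamma'$ and $\delta_c = \tilde{\Gamma} + \tilde{\Gamma}'$, where
\begin{align*}
\Gamma &= \bar{\partial} + c \, \partial t \wedge, & \tilde{\Gamma} &= \bar{\partial}^* + c \, (\partial t \wedge)^*, \\
\Gamma' &= \partial + c \, \bar{\partial} t \wedge, & \tilde{\Gamma}' &= \partial^* + c \, (\bar{\partial} t \wedge)^*.
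\end{align*}
Since $t$ is pluriharmonic, each of these four operators has square zero, and $\Gamma$ anticommutes with $\Gamma'$. The K\"ahler identities give $\tilde{\Gamma} = -\sqrt{-1} \, [\Lambda,\Gamma']$ and $\tilde{\Gamma}' = \sqrt{-1} \, [\Lambda,\Gamma]$. For real $c$, these are C.~Simpson's identities for a harmonic bundle of rank one (\cite{Simpson}, Sections 1 and 2). As in the untwisted case, they imply
\begin{equation}
\label{simpson}
\Delta_c = 2 \, (\Gamma \tilde{\Gamma} + \tilde{\Gamma} \Gamma) = 2 \, (\Gamma' \tilde{\Gamma}' + \tilde{\Gamma}' \Gamma').
\end{equation}
Being polynomial in $c$, this identity holds for all $c \in \mathbb{C}$.

Let $S$ be the involution which acts on $(p,q)$-forms by $(-1)^p$. By (\ref{simpson}), we have $S \Delta_c = \Delta_{-c} S$. The complex linear Hodge star satisfies $* \Delta_c = \Delta_{-c} *$. Therefore
\begin{equation}
\label{symmetry}
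S * \Delta_c = \Delta_c \, S *.
\end{equation}
Let $\mathscr{S}$ be the sector $\{-\rho \, e^{\sqrt{-1} \, \tau}: \rho>0, \ |\tau| < \frac{\pi}{6n}\}$. The next proof uses the accretivity argument known from perturbed Dirac operators (compare \cite{AKM}).

\begin{lemma}
\label{sector}
For $c \in \mathscr{S}$ and every test form $v$, we have
\[\|v\| + \|d_c v\| + \|\delta_c v\| \leq C \, \|(1+\Delta_c) v\|,\]
where $C$ is an absolute constant.
\end{lemma}

\textbf{Proof.}
Write $c = -\rho \, e^{\sqrt{-1} \, \tau}$, and let $\Theta$ act on $(p,q)$-forms by $e^{2\sqrt{-1} \, p\tau}$. This operator is unitary, and $\re \Theta \geq \frac{1}{2}$. Since $c = e^{2\sqrt{-1} \, \tau} \, \bar{c}$, we have $\Theta \tilde{\Gamma} = \Gamma^* \Theta$, and hence $\Theta^{-1} \Gamma = \tilde{\Gamma}^* \Theta^{-1}$. It follows that
\begin{align*}
\re \, \langle \Theta \, (1+2\tilde{\Gamma}\Gamma) v,v \rangle &\geq \tfrac{1}{2} \, \|v\|^2 + \|\Gamma v\|^2, \\
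\re \, \langle \Theta^{-1} \, (1+2\Gamma\tilde{\Gamma}) v,v \rangle &\geq \tfrac{1}{2} \, \|v\|^2 + \|\tilde{\Gamma} v\|^2.
\end{align*}
By (\ref{simpson}), the product of $1+2\tilde{\Gamma}\Gamma$ and $1+2\Gamma\tilde{\Gamma}$, in either order, is $1+\Delta_c$. Applying the two inequalities one after the other gives
\[\|v\| + \|\Gamma v\| \leq C \, \|(1+2\tilde{\Gamma}\Gamma) v\| \leq C \, \|(1+\Delta_c) v\|.\]
The opposite order bounds $\|\tilde{\Gamma} v\|$. Exchanging the roles of $p$ and $q$ bounds $\|\Gamma' v\|$ and $\|\tilde{\Gamma}' v\|$. \qed

\begin{lemma}
\label{resolvent}
Suppose that the metric is complete and $|dt|$ is bounded. Let $D_c = d_c+\delta_c$, with domain $\dom D$. Then $R_c = (1+D_c^2)^{-1}$ exists and is holomorphic for $c \in \mathscr{S}$. Moreover,
\[\|R_c f\| + \|d_c R_c f\| + \|\delta_c R_c f\| \leq C \, \|f\|\]
with an absolute constant $C$.
\end{lemma}

\textbf{Proof.}
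We have $D_c = D+cA$, where $A$ is bounded and self-adjoint. Let $\mathscr{S}'$ be the set of all $c \in \mathscr{S}$ for which both operators $D_c \pm \sqrt{-1}$ are invertible. This set is open and contains the negative real axis.

We claim that, for $c \in \mathscr{S}'$, the image of the test forms under $1+\Delta_c$ is dense. A form $w \in L^2$ orthogonal to this image is smooth and satisfies $D_{\bar{c}}^2 w = -w$. Let $\zeta$ be a compactly supported function with $0 \leq \zeta \leq 1$ and $|d\zeta| \leq 1$. Since $D_c-D_{\bar{c}}$ is bounded,
\[\|\zeta D_{\bar{c}} w\|^2 = \langle w,D_c(\zeta^2 D_{\bar{c}} w) \rangle \leq \|w\|^2 + C' \, \|w\| \, \|\zeta D_{\bar{c}} w\|.\]
By completeness, $D_{\bar{c}} w \in L^2$, and both $w$ and $D_{\bar{c}} w$ lie in $\dom D$. The operators $D_{\bar{c}} \pm \sqrt{-1}$ are adjoints of invertible operators, so $w=0$.

The estimate for $c \in \mathscr{S}'$ now follows from Lemma \ref{sector}. It gives a uniform bound for $(D_c \mp \sqrt{-1})^{-1} = (D_c \pm \sqrt{-1}) \, R_c$ on $\mathscr{S}'$. Hence $\mathscr{S}'$ is closed in $\mathscr{S}$, and $\mathscr{S}' = \mathscr{S}$. \qed \\

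\textbf{Proof of Proposition \ref{local.stokes}.}
For $\varepsilon>0$, the metric $\omega_\varepsilon = \omega + \varepsilon \, \sqrt{-1} \, \partial t \wedge \bar{\partial} t$ is K\"ahler and complete, and $dt$ is bounded with respect to it. Let $R_c^\varepsilon$ be given by Lemma \ref{resolvent}. By Montel's theorem and a diagonal argument, there is a sequence $\varepsilon \to 0$ along which $R_c^\varepsilon f$ converges weakly in $L_{\text{\rm loc}}^2(N)$, for all $c \in \mathscr{S}$ and all test forms $f$. Call the limit $R_c f$. The forms $R_c f$, $d_c R_c f$, and $\delta_c R_c f$ are holomorphic functions of $c$ with values in $L^2(\omega)$, of norm at most $C \, \|f\|$.

Let $v \in \dom d_{\max}$. Since $|e^{-ct}| \leq 1$ for $\re c<0$, the function
\[\Phi(c) = \int_N e^{-ct} \, \big ( \langle R_c f,dv \rangle - \langle \delta_c R_c f,v \rangle \big ) \, \omega^n\]
is holomorphic on $\mathscr{S}$. Suppose that $c \leq -1$ is real, and put $x = e^{-ct} \, v$. Then $d_c x = e^{-ct} \, dv \in L^2$. Moreover, $|dt| \, |x| \leq |dg| \, |v| \in L^2$, because $|dg|$ is bounded. We may therefore cut off $x$ by translates of a fixed function of $t$. We may also cut it off near $\{|z|=1\}$, as $\Omega$ is complete. Thus $x$ is a limit of test forms in the graph norm of $d_c$, which means that $\Phi(c) = 0$. By the identity theorem, $\Phi$ vanishes on all of $\mathscr{S}$.

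Next, let $c \to 0$ along a sequence of negative numbers such that $R_c f$ has a weak limit $Rf$ for every test form $f$. The equation $\Phi(c)=0$ becomes $\langle Rf,dv \rangle = \langle \delta Rf,v \rangle$ for all $v \in \dom d_{\max}$. Hence $Rf \in Q_{\max}$. For real $c$, the operator $R_c^\varepsilon$ commutes with the operators $d_c$ and $\delta_c$ of the metric $\omega_\varepsilon$. So $dRf = Rdf$ and $\delta Rf = R\delta f$ lie in $Q_{\max}$ as well. This shows that $Rf \in \dom \Delta_{\max}$, and therefore $R = (1+\Delta_{\max})^{-1}$.

By (\ref{symmetry}), the unitary operator $S*$ commutes with $R$. It therefore preserves the form domain $Q_{\max}$. In other words,
\[S \, Q_{\min} = Q_{\max}.\]
We now argue by induction on the degree. Assume that $d_{\min} = d_{\max}$ on $(k-1)$-forms, which is vacuous for $k=0$. Then $\delta_{\min} = \delta_{\max}$ on $k$-forms, so that $Q_{\min} \subset Q_{\max}$ in degree $k$. Since $S$ is an involution which preserves the degree, applying $S$ gives the opposite inclusion. Finally, every $k$-form in $\dom d_{\max}$ is the sum of a form in the closure of the range of $d_{\min}$ and a form orthogonal to that range. The first summand lies in $\ker d_{\min}$, and the second lies in $Q_{\max} = Q_{\min}$. So $d_{\min} = d_{\max}$ on $k$-forms. \qed

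\begin{corollary}
\label{global.stokes}
Let $\omega$ be a K\"ahler metric on $M \setminus \Sigma$ which locally dominates a positive multiple of the Euclidean metric. Then every section of $\LL_\omega$ with compact support in $M$ lies in $\dom d_{\min}$. In particular, $\omega$ has the Stokes property if $M$ is compact. The complex $\LL_\omega$ does not change if $\Sigma$ is replaced by a larger nowhere dense analytic set.
\end{corollary}

\textbf{Proof.}
By a partition of unity, we may assume that the support is a compact subset of $U$ for some chart. Near the support, $\omega$ is uniformly equivalent to $\omega+\Omega$, and Proposition \ref{local.stokes} applies. For the last statement, note that a limit of test forms in the graph norm satisfies the equation for its exterior derivative across the additional set. \qed \\

We will work with two classes of K\"ahler metrics. In the \textit{local case}, they are the metrics $\omega \geq \Omega$ on the set $N$ of a chart. In the \textit{compact case}, they are the admissible metrics on $N = M \setminus \Sigma$.

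In the compact case there is a smooth function $\psi \leq -1$ on $N$ such that
\begin{equation}
\label{psi}
\ddb \psi \geq -\omega, \qquad \psi \to -\infty \text{ along } \Sigma.
\end{equation}
Following \cite{Demailly}, one takes a small multiple of $\log \sum_\alpha \chi_\alpha^2 \, |g_\alpha|^2$ and subtracts a constant. Here the $g_\alpha$ are local systems of generators for the ideal of $\Sigma$, and the $\chi_\alpha$ form a partition of unity.

\begin{proposition}
\label{kahler.identities}
In both cases, the self-adjoint operator $\Delta$ commutes with $L$, with $\Lambda$, and with the projections onto $(p,q)$-forms. In particular, $L$ and $\Lambda$ preserve $\dom D$, and $\|DLv\| + \|D\Lambda v\| \leq C(n) \, \|Dv\|$.
\end{proposition}

\textbf{Proof.}
We approximate by complete metrics, as in \cite{Demailly} and \cite{Ohsawa}. Let $\tilde{\omega} = \omega + \sqrt{-1} \, \partial t \wedge \bar{\partial} t$ in the local case, and $\tilde{\omega} = 2\omega - \ddb \log(-\psi)$ in the compact case. The K\"ahler metrics $\omega + \varepsilon \, \tilde{\omega}$ are complete. Their Laplacians $\Delta^\varepsilon$ are essentially self-adjoint, and so have the stated commutation properties.

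Let $f$ be a test form, and let $w$ be a weak limit of $(1+\Delta^\varepsilon)^{-1} f$ as $\varepsilon \to 0$. Then $w$, $dw$, $\delta w$, $\delta dw$, and $d\delta w$ lie in $L^2(\omega)$. By the Stokes property, $w \in \dom \Delta$, so $w = (1+\Delta)^{-1} f$. The commutation relations therefore pass to the limit. The last assertion holds because $\|Dv\| = \|\Delta^{\frac{1}{2}} v\|$. \qed

\section{An estimate for the variation of the $L^2$ norm}

\label{variation}

In this section all metrics belong to one of the two classes above, and constants depend only on $n$. The first lemma is a version of the integration by parts used by H.~Donnelly and C.~Fefferman \cite{Donnelly-Fefferman} and by M.~Gromov \cite{Gromov}.

\begin{lemma}
\label{commutator}
Let $\eta$ be a smooth bounded real one-form such that $\theta = d\eta$ is bounded and of type $(1,1)$. For $v \in \dom D$, we have
\[|\langle [\theta \wedge,\Lambda] v,v \rangle| \leq C \, \Big ( \sup_{\text{\rm supp} \, v} |\eta| \Big ) \, \|v\| \, \|Dv\|.\]
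\end{lemma}

\textbf{Proof.}
If $x \in \dom d$, then $\eta \wedge x \in \dom d$ and $\theta \wedge x = d(\eta \wedge x) + \eta \wedge dx$. Taking $x = \Lambda v$ and $x=v$ gives
\begin{align*}
\langle \theta \wedge \Lambda v,v \rangle &= \langle \eta \wedge \Lambda v,\delta v \rangle + \langle \eta \wedge d\Lambda v,v \rangle, \\
\langle \theta \wedge v,Lv \rangle &= \langle \eta \wedge v,\delta Lv \rangle + \langle \eta \wedge dv,Lv \rangle.
\end{align*}
Proposition \ref{kahler.identities} bounds all four terms on the right. \qed

\begin{lemma}
\label{norm.variation}
Let $\omega' = \omega + \theta$, where $\theta = \ddb \varphi$ and $d\varphi$ is bounded. If $\frac{1}{64} \, \omega \leq \omega' \leq 64 \, \omega$, then every $v \in \dom D$ satisfies
\[\|v\|_{\omega'}^2 \leq \|v\|^2 + C \, \sup |d\varphi| \, \|v\| \, \|Dv\| + C \, \sup |\theta|^2 \, \|v\|^2.\]
Everything on the right hand side is computed with respect to $\omega$.
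\end{lemma}

\textbf{Proof.}
Choose a unitary coframe $e_j$ in which $\theta$ is diagonal, with eigenvalues $\theta_j$. Passing from $\omega$ to $\omega'$ multiplies the density $|e_I \wedge \bar{e}_J|^2 \, \omega^n$ by
\[\prod_{j=1}^n (1+\theta_j) \, \prod_{j \in I} (1+\theta_j)^{-1} \, \prod_{j \in J} (1+\theta_j)^{-1}.\]
The linear term of this expression is the eigenvalue of $-[\theta \wedge,\Lambda]$ on $e_I \wedge \bar{e}_J$, and the remainder is $O(|\theta|^2)$. Now apply Lemma \ref{commutator}. \qed \\

To get from a gradient bound to an oscillation bound, we choose a suitable path of metrics. Let $\omega_-$ and $\omega_+ = \omega_- + \ddb \varphi$ be uniformly equivalent, let $d\varphi$ be bounded, and suppose that $\osc \varphi \leq \varepsilon^2/2$. Only $\varepsilon$ will enter the estimates. After adding a constant, $h = \varphi/\varepsilon^2$ takes values in $[\frac{1}{4},\frac{3}{4}]$. Put
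\[\omega_* = (1-h) \, \omega_- + h \, \omega_+ + \varepsilon^2 \, \sqrt{-1} \, \partial h \wedge \bar{\partial} h.\]
Then $\omega_* = \omega_\pm + \ddb \varphi_\pm$, where $\varphi_- = \frac{1}{2} \, \varepsilon^2 h^2$ and $\varphi_+ = \frac{1}{2} \, \varepsilon^2 (1-h)^2$. Furthermore,
\[\omega_\pm \leq 4 \, \omega_*, \qquad |d\varphi_\pm|_{\omega_*} \leq C\varepsilon.\]
For either sign and $0 \leq s \leq 1$, let
\[\omega_\pm^s = (1-s) \, \omega_\pm + s \, \omega_*.\]
We have $\omega_\pm^s \geq s \, \omega_*$. For $s' \leq s$, we also have $\frac{s'}{s} \, \omega_\pm^s \leq \omega_\pm^{s'} \leq 4 \, \omega_\pm^s$. Hence, if $s,s' \in (0,1]$ and $\frac{1}{64} \leq \frac{s'}{s} \leq 64$, Lemma \ref{norm.variation} gives
\begin{equation}
\label{step}
\|v\|_{s'}^2 \leq \|v\|_s^2 + C\varepsilon \, \frac{|s-s'|}{\sqrt{s}} \, \|v\|_s \, \|D_s v\|_s + C \, \frac{|s-s'|^2}{s^2} \, \|v\|_s^2,
\end{equation}
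where the subscript $s$ refers to $\omega_\pm^s$.

In a chart, we say that an operator has \textit{propagation at most $\rho$} if it enlarges supports by at most $\rho$ in the Euclidean distance.

\begin{proposition}
\label{transport}
In the local case, let $\omega_\pm$ and $\varepsilon$ be as above. There are operators
\[T: L^2(\omega_-) \to L^2(\omega_+), \quad T': L^2(\omega_+) \to L^2(\omega_-), \quad H: L^2(\omega_-) \to L^2(\omega_-)\]
of degrees $0$, $0$, and $-1$, which preserve $\dom d$ and satisfy
\[dT = Td, \qquad dT' = T'd, \qquad 1-T'T = dH+Hd.\]
We have $\|T\| + \|T'\| \leq C$ and $\|H\| \leq C\varepsilon$, and all three operators have propagation at most $C\varepsilon$.
\end{proposition}

\textbf{Proof.}
First consider a single metric. If $\chi$ is a bounded real function with $|d\chi| \leq 1$, then $\chi$ preserves $\dom D$ and $\|[D,\chi]\| \leq 1$. Gronwall's inequality gives $\|e^{\tau\chi} \, e^{\sqrt{-1} \, sD} \, e^{-\tau\chi}\| \leq e^{\tau |s|}$ for $\tau>0$. Letting $\tau \to \infty$, we see that $\cos(sD)$ has propagation at most $C \, |s|$. For $a>0$, define
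\[F = \frac{\sin(aD)}{aD} = \frac{1}{a} \int_0^a \cos(sD) \, ds, \qquad G = \delta \int_0^a \frac{(a-s)^2}{2a} \, \cos(sD) \, ds.\]
The second integral equals $D^{-2} \, (1-F)$. Both integrals are functions of $\Delta$, so they preserve the degree and commute with $d$. By the spectral theorem,
\begin{equation}
\label{smoothing}
1-F = dG+Gd, \qquad \|F\| \leq 1, \qquad \|DF\| \leq a^{-1}, \qquad \|G\| \leq a.
\end{equation}
Both $F$ and $G$ have propagation at most $Ca$.

For $i \in \mathbb{Z}$, let $s_i = (1+|i|)^{-6}$ and $a_i = \varepsilon \, (1+|i|)^{-2}$. Let $\gamma_i = \omega_-^{s_i}$ for $i \leq 0$ and $\gamma_i = \omega_+^{s_i}$ for $i \geq 0$. Any two of these metrics are uniformly equivalent, so they share the domain of $d$. Let $F_i$ and $G_i$ be the operators associated with $\gamma_i$ and $a_i$. Since $|s_i-s_{i \pm 1}| \leq C \, (1+|i|)^{-7}$, the inequalities (\ref{step}) and (\ref{smoothing}) yield
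\[\|F_i v\|_{\gamma_{i \pm 1}} \leq \big ( 1 + C \, (1+|i|)^{-2} \big ) \, \|v\|_{\gamma_i}.\]
The product of these factors over all $i$ converges. Thus every product of consecutive operators $F_i$, in increasing or in decreasing order, has norm at most $C$ between the $L^2$ spaces of its first and last metric.

Choose $\nu$ so large that $\gamma_{\pm \nu}$ is within a factor $2$ of $\omega_\pm$, and set
\[T = F_\nu \cdots F_{-\nu}, \qquad T' = F_{-\nu} \cdots F_\nu,\]
\[H = \sum_{i=-\nu}^\nu F_{-\nu} \cdots F_{i-1} \, (1+F_i) \, G_i \, F_{i-1} \cdots F_{-\nu}.\]
By (\ref{smoothing}), the operator $dH+Hd$ is the same sum with $(1+F_i) \, G_i$ replaced by $1-F_i^2$. That sum telescopes to $1-T'T$. The bounds for $\|H\|$ and for the propagation follow from $\sum_i a_i \leq C\varepsilon$. \qed

\section{A comparison theorem for the local cohomology}

\label{comparison}

Fix a chart, and let $\omega$ and $\omega'$ be locally admissible metrics with bounded potentials near the closure of $U$. By Corollary \ref{global.stokes}, we may assume that $\Sigma = \{g=0\}$. For open sets $V \subset W \subset U$, let $r_\omega^k(W,V)$ be the rank of the restriction map $H^k(W,\LL_\omega) \to H^k(V,\LL_\omega)$. We say that $\omega$ has \textit{finite type} if these ranks are finite whenever $V \Subset W$.

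\begin{lemma}
\label{closed.range}
Suppose that $\omega$ has finite type and $V \Subset W$. There is a constant $C$ with the following property. If a closed form $f \in L^2(W)$ has a primitive in $L^2(V)$, then it has one of norm at most $C \, \|f\|_{L^2(W)}$.
\end{lemma}

\textbf{Proof.}
The pairs $(f,e) \in L^2(W) \times L^2(V)$ with $df=0$ and $de = f|_V$ form a Hilbert space. Its image under the first projection has finite codimension among the closed forms in $L^2(W)$. So this image is closed, and the open mapping theorem applies. \qed

\begin{proposition}
\label{rank}
If $\omega'$ has finite type and $V \Subset V_1 \Subset W_1 \Subset W$, then
\[r_\omega^k(W,V) \leq r_{\omega'}^k(W_1,V_1).\]
\end{proposition}

\textbf{Proof.}
Choose open sets $V \Subset V_2 \Subset V_1$ and $W_1 \Subset W_2 \Subset W_3 \Subset W$. Write $\omega = \ddb \varphi$ and $\omega' = \ddb \varphi'$, with bounded potentials normalized by $\varphi \geq \varphi'+2$. For $\sigma>0$, put
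\[\gamma = \Omega + \sigma \, \omega, \qquad \gamma' = \Omega + \sigma \, \omega', \qquad \gamma_j = \Omega + \sigma \, \ddb \rmax \Big ( \varphi + \frac{t}{j},\varphi' \Big ).\]
The metrics $\gamma$ and $\gamma'$ define the same sheaves as $\omega$ and $\omega'$, and $\gamma_j \geq \Omega$. On any given compact subset of $N$, we have $\gamma_j = \gamma$ for large $j$.

For fixed $j$, the potentials of $\gamma_j$ and $\gamma'$ agree where $|g|$ is small. The rest of $N$ is relatively compact in the set where $\varphi$, $\varphi'$, and $t$ are smooth. The difference of the two potentials has oscillation at most $C\sigma$, independently of $j$. So Proposition \ref{transport} applies to $\omega_- = \gamma_j$ and $\omega_+ = \gamma'$. It gives operators $T_j$, $T_j'$, $H_j$ which are uniformly bounded and have propagation at most $C\sqrt{\sigma}$. We fix $\sigma$ so that this is much smaller than the gaps between the open sets chosen above.

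Let $r = r_{\omega'}^k(W_1,V_1)$, and let $v^0,\hdots,v^r \in \LL_\omega(W)$ be closed $k$-forms. We must show that a nontrivial linear combination of them is exact on $V$. By the Stokes property, there are test forms $v_j^l$, bounded in $L^2(\gamma)$, such that $v_j^l \to v^l$ and $dv_j^l \to 0$ in $L^2(W_3,\gamma)$. After passing to a subsequence of the metrics, we may assume that $\gamma_j = \gamma$ on the support of $v_j^l$. The forms $T_j v_j^l$ are then bounded in $L^2(\gamma')$, and $dT_j v_j^l \to 0$ in $L^2(W_2,\gamma')$.

By Lemma \ref{closed.range}, there are forms $x_j^l \to 0$ in $L^2(W_1,\gamma')$ such that $T_j v_j^l - x_j^l$ is closed on $W_1$. By the definition of $r$, there is a unit vector $\tau_j \in \mathbb{C}^{r+1}$ for which $T_j v_j - x_j$ is exact on $V_1$, where
\[v_j = \sum_l \tau_j^l \, v_j^l, \qquad x_j = \sum_l \tau_j^l \, x_j^l.\]
A second application of Lemma \ref{closed.range} gives $T_j v_j = x_j + de_j$ on $V_2$, with $e_j$ bounded in $L^2(V_2,\gamma')$.

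Let $\zeta$ be a cutoff function supported in $V_2$, and equal to $1$ at all points within the propagation distance of $V$. On $V$, the identity $1-T_j' T_j = dH_j + H_j d$ gives
\[v_j = d \big ( T_j'(\zeta e_j) + H_j v_j \big ) + T_j'(\zeta x_j) + H_j \, dv_j.\]
The form in the large parentheses is bounded in $L^2(\gamma_j)$, and the last two terms tend to $0$ in $L^2(V,\gamma_j)$. Pass to a subsequence along which $\tau_j \to \tau$ and the form in the parentheses converges weakly in $L_{\text{\rm loc}}^2(N)$. Its limit $e$ lies in $L^2(\gamma)$, and $\sum_l \tau^l \, v^l = de$ on $V$. \qed

\begin{proposition}
\label{invariance}
If $\LL_{\omega'} \cong \IC$ on $U$, then $\LL_\omega \cong \IC$ on $U$.
\end{proposition}

\textbf{Proof.}
The metric $\omega'$ has finite type. By Proposition \ref{rank}, so does $\omega$. Hence Proposition \ref{rank} also holds with $\omega$ and $\omega'$ interchanged. We verify the conditions of Theorem \ref{axioms}.

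Let $x$ lie in a stratum $Z$ of dimension $l$. Write $B_\rho = B_\rho(x)$, and let $b_k$ be the dimension of the $k$-th cohomology of $\IC$ at $x$. The two rank inequalities give
\begin{equation}
\label{constant.rank}
r_\omega^k(B_\rho,B_{\rho'}) = b_k
\end{equation}
for all small $\rho>\rho'$. So the $k$-th cohomology sheaf of $\LL_\omega$ has a stalk of dimension $b_k$ at $x$, and likewise at every nearby point of $Z$.

If $y \in Z \cap B_{\rho/2}$, the same inequalities give $r_\omega^k(B_\rho,B_{\rho'}(y)) = b_k$ for all small $\rho'$. The image of $H^k(B_\rho,\LL_\omega)$ in $H^k(B_{\rho/2},\LL_\omega)$ has dimension $b_k$, and it therefore maps isomorphically onto the stalk at $y$. Thus the cohomology sheaves are locally constant of finite rank on $Z$. If $l<n$, they vanish there in degrees $k \geq n-l$.

It remains to show that $H_c^k(B_\rho,\LL_\omega) = 0$ if $l<n$ and $k \leq n+l$. As this group does not depend on $\rho$, it suffices to find a primitive in a larger ball. Let $f$ be a closed $k$-form in $\LL_\omega$ with compact support in $B_\rho$, and let $v$ be a test form of degree $2n-k$. Lemma \ref{closed.range} gives a form $v'$ on $B_{2\rho}$ with
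\[dv' = dv, \qquad \|v'\|_{L^2(B_{2\rho})} \leq C \, \|dv\|_{L^2(B_{3\rho})}.\]
Since $2n-k \geq n-l$, equation (\ref{constant.rank}) shows that $v-v'$ is exact on $B_\rho$. By Corollary \ref{global.stokes},
\[\bigg | \int f \wedge v \bigg | = \bigg | \int f \wedge v' \bigg | \leq C \, \|f\| \, \|dv\|_{L^2(B_{3\rho})}.\]
The Hahn-Banach theorem now provides a form $e \in L^2$, vanishing outside $B_{3\rho}$, with $de = f$. \qed

\section{The background metric}

\label{background.metric}

By Proposition \ref{invariance}, it is enough to compute the local cohomology for one metric near each point. We choose a metric that is strongly pinched at that point.

\begin{theorem}
\label{local.theorem}
For every locally admissible metric $\omega$, there is a canonical isomorphism $\LL_\omega \cong \IC$ in the derived category.
\end{theorem}

\textbf{Proof.}
By Theorem \ref{axioms}, the assertion is local. We use induction on $n$, the case $n=0$ being trivial. Embed a neighborhood of a given point into $\mathbb{C}^m$, with that point at the origin, and stratify it as in Theorem \ref{lipschitz}. Let $\omega_e$ be the Euclidean metric. By Corollary \ref{global.stokes}, we may compute $\LL_{\omega_e}$ on $M \setminus M^{n-1}$.

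Near a point in a stratum of dimension $l \geq 1$, the space $M$ is bi-Lipschitz equivalent to $M' \times (-1,1)^{2l}$. By (\ref{homotopy}), the complex $\LL_{\omega_e}$ is quasi-isomorphic to the pull-back of the corresponding complex on $M'$. The induction hypothesis gives $\LL_{\omega_e} \cong \IC$ near such a point. If the origin is one of these points, Proposition \ref{invariance} finishes the proof. So we may assume that $M^0 = \{0\}$.

Let $b$ be a large integer, and let $\Psi$ be the map on $\mathbb{C}^m$ whose components are all monomials of degrees $b$ and $b+1$. It is proper and injective, and it is an immersion away from $0$. Hence $\Psi(M)$ is an analytic germ which is homeomorphic to $M$, and biholomorphic to $M$ away from $0$. Its Euclidean metric $\omega_b$ is uniformly equivalent to $|z|^{2b-2} \, \omega_e$. Both $\omega$ and $\omega_b$ are locally admissible on $\Psi(M)$. By Proposition \ref{invariance}, it suffices to show that $\LL = \LL_{\omega_b}$ is isomorphic to $\IC$.

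This is already known away from $0$. In view of the last sentence of Theorem \ref{axioms}, we have to prove two things. The cohomology of the stalk $\LL_0$ must vanish in degrees $k \geq n$, and it must map isomorphically to the cohomology of a punctured neighborhood in degrees $k<n$.

Let $Y = (M \setminus M^{n-1}) \cap \{|z| = \rho\}$ for a small $\rho$. The flow of the vector field in Proposition \ref{auxiliary.result} identifies $B_\rho(0) \setminus M^{n-1}$ with $Y \times (-\infty,0)$, in such a way that $|z| = \rho \, e^s$. This identification is locally bi-Lipschitz, with distortion at most $Ce^{C|s|}$ between $\omega_e$ and the product metric. By (\ref{homotopy}), the cohomology of $\LL$ on a punctured ball is $H_{(2)}^*(Y)$. It has finite dimension, since $\LL \cong \IC$ there.

Let $\|v\|_{(s)}$ be the $L^2$ norm over $Y \times [s-1,s]$ in the product metric. On $k$-forms, the $L^2$ density of $\omega_b$ is comparable to $|z|^{(2b-2)(n-k)}$ times that of $\omega_e$. Hence there is a number $A>0$, independent of $b$, such that for $k$-forms near $0$
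\begin{align*}
v \in L^2(\omega_b) \quad &\Longrightarrow \quad \|v\|_{(s)} = O \big ( e^{(b(n-k)+A) \, |s|} \big ), \\
\|v\|_{(s)} = O \big ( e^{(b(n-k)-A) \, |s|} \big ) \quad &\Longrightarrow \quad v \in L^2(\omega_b).
\end{align*}
We fix $b>2A$. Then the pull-back of an $L^2$ form on $Y$ of degree less than $n$ lies in $L^2(\omega_b)$. So the map $H^k(\LL_0) \to H_{(2)}^k(Y)$ is surjective for $k<n$.

Let $v \in \LL_0$ be closed of degree $k \leq n$. The form $Kv$ satisfies the same growth bound as $v$ and has degree $k-1$, so $Kv \in L^2(\omega_b)$. Since $v = Pv+dKv$, the form $v$ is exact in $\LL_0$ whenever $Pv$ is exact on $Y$. So the map is injective for $k \leq n$.

Now let $k=n$, and let $w$ be a closed $L^2$ form of degree $n-1$ on $Y$. Put $\zeta(s) = \int_s^0 \chi$, where $\chi$ is the function in the definition of $P$. Then $\zeta w$ is a section of $\LL$ with compact support. Corollary \ref{global.stokes}, applied on $\Psi(M)$, gives
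\[0 = \int d(\zeta w) \wedge v = \pm \int_Y w \wedge Pv.\]
As $w$ is arbitrary, $Pv$ lies in the closure of the exact forms on $Y$. These form a closed subspace, because $H_{(2)}^n(Y)$ has finite dimension. Hence $Pv$ is exact, and $H^n(\LL_0) = 0$.

Finally, let $v \in \LL_0$ be closed of degree $k>n$. Then $\|v\|_{(s)}$ decays exponentially. Translating $\chi$ to $-\infty$ in (\ref{homotopy}) gives $v = d\int_{-\infty}^s v_2$. The primitive satisfies the same decay bound as $v$ and has degree $k-1$, so it lies in $L^2(\omega_b)$. Hence $H^k(\LL_0) = 0$. \qed

\begin{proposition}
\label{compactness}
If $M$ is compact and $\omega$ is a smooth K\"ahler form on $M$, then $\Delta$ has compact resolvent.
\end{proposition}

\textbf{Proof.}
Locally, $\omega$ is uniformly equivalent to the Euclidean metric. Call a point of a complex space \textit{good} if it has a neighborhood $W$ on which the Euclidean metric has the following property. Whenever $v_j$ and $w_j$ are supported in a fixed compact subset of $W$, are bounded in the graph norm of $d$, and $v_j \to 0$ weakly in $L^2$, we have $\int v_j \wedge w_j \to 0$. This notion is bi-Lipschitz invariant.

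Suppose that $x_j$ is bounded in $\dom D$ and tends weakly to $0$. Taking $v_j = \zeta x_j$ and $w_j = \zeta * \bar{x}_j$ with a cutoff function $\zeta$, we see that $x_j \to 0$ in $L^2$ near every good point. It therefore suffices to prove that every point is good. We use induction on $n$ and Theorem \ref{lipschitz}; the case $n=0$ is trivial.

Consider first $M' \times (-1,1)^{2l}$, where $l \geq 1$. Mollification at scale $a$ in the second factor is chain homotopic to the identity, by a homotopy of norm $O(a)$. By the Stokes property, mollifying $v_j$ and $w_j$ changes $\int v_j \wedge w_j$ by $O(a)$, uniformly in $j$. After mollifying, the coefficients of $v_j$ and $w_j$ on each slice $M' \times \{y\}$ are bounded in the graph norm, uniformly in $j$ and $y$. Those of $v_j$ tend weakly to $0$. By the induction hypothesis and dominated convergence, the integrals tend to $0$.

It remains to treat the center of a chart in which all other points are good. We use the metric $\Omega$. By (\ref{smoothing}), replacing $v_j$ by $F^2 v_j$ changes the integrals by $O(a)$. So it suffices to prove that $v_j \to 0$ in $L^2$ under the additional assumption that $v_j$ is bounded in $\dom \Delta$. We already know that $v_j$, $dv_j$, and $\delta v_j$ tend to $0$ in $L^2$ away from the center.

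We have $\Omega = d\eta$, where $\eta$ is bounded and $|\eta| \leq C \, |z|$. Since $[L,\Lambda] = k-n$ on $k$-forms, Lemma \ref{commutator} gives $\|x\| \leq C\rho \, \|Dx\|$ for every $x \in \dom D$ of degree $k \neq n$ supported in $B_\rho(0)$. Let $\zeta$ be a cutoff function supported in $B_\rho(0)$ and equal to $1$ near $0$. If $v_j$ has degree $k \neq n$, we obtain $\limsup_j \|\zeta v_j\| \leq C\rho$. Since $\rho$ is arbitrary, $v_j \to 0$.

If $k=n$, the same reasoning shows that $dv_j \to 0$ and $\delta v_j \to 0$. By Theorem \ref{local.theorem}, small balls have no cohomology in degree $n$. Two applications of Lemma \ref{closed.range} give $v_j = x_j+de_j$ near $0$, with $x_j \to 0$ and $e_j$ bounded in $L^2$. For small $\rho$, it follows that
\[\|\zeta v_j\|^2 = \langle x_j,\zeta^2 v_j \rangle + \langle e_j,\delta(\zeta^2 v_j) \rangle \to 0.\]
So the center is good as well. \qed

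\section{An estimate for the eigenvalues}

\label{eigenvalues}

We return to the compact case and prove Theorem \ref{eigenvalue.theorem}. By Theorem \ref{local.theorem}, the $L^2$ cohomology of an admissible metric has finite dimension, so $d$ has closed range. For an exact form $f$, let $[f]_\omega$ be the smallest norm of a primitive of $f$. This equals $\|\Delta^{-\frac{1}{2}} f\|$. Fix $k$ and $j$. As in J.~Dodziuk's paper \cite{Dodziuk}, we use the formula
\begin{equation}
\label{minmax}
\kappa(\omega) := \lambda_{k,j}(\omega)^{-\frac{1}{2}} = \sup_{\mathcal{E}} \, \inf_{0 \neq f \in \mathcal{E}} \frac{[f]_\omega}{\|f\|_\omega},
\end{equation}
where $\mathcal{E}$ runs over the $j$-dimensional spaces of exact $k$-forms.

\begin{lemma}
\label{eigenvalue.special.case}
Theorem \ref{eigenvalue.theorem} holds if $\varphi$ is constant near $\Sigma$.
\end{lemma}

\textbf{Proof.}
We may assume that $\varphi$ is not constant. Let $\varepsilon^2 = 2 \osc \varphi$, $\omega_- = \omega$, and $\omega_+ = \omega'$. Consider either of the two paths $\omega_\pm^s$ of Section \ref{variation}, and write $\kappa(s) = \kappa(\omega_\pm^s)$. The metrics on the path agree outside a compact subset of $N$, so $\kappa$ is a Lipschitz function on $[0,1]$.

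Fix $s \in (0,1)$ and $\mu > \kappa(s)^{-1}$. The spectral subspace of $\Delta_s$ for the interval $[0,\mu^2]$ contains a $j$-dimensional space $\mathcal{E}$ of exact $k$-forms. Let $0 \neq f \in \mathcal{E}$, let $e$ be the primitive of $f$ with the smallest norm at time $s$, and let $w = *_s \bar{e}$. Then $\|e\|_s \geq \mu^{-1} \, \|f\|_s$, and $w$ lies in the same spectral subspace. For $s'$ close to $s$, inequality (\ref{step}) gives
\[\|f\|_{s'} \leq (1+\beta) \, \|f\|_s, \qquad \|w\|_{s'} \leq (1+\beta) \, \|e\|_s,\]
where
\[\beta = C\varepsilon\mu \, \frac{|s-s'|}{\sqrt{s}} + C \, \frac{|s-s'|^2}{s^2}.\]
The form $e$ is orthogonal to all closed forms at time $s$. So every primitive $e'$ of $f$ satisfies
\[\|e\|_s^2 = \int e' \wedge w \leq \|e'\|_{s'} \, \|w\|_{s'}.\]
Thus $[f]_{s'} \geq (1+\beta)^{-1} \, \|e\|_s$, and (\ref{minmax}) gives $\kappa(s') \geq \mu^{-1} \, (1-2\beta)$. Letting $\mu \to \kappa(s)^{-1}$, we find
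\[\kappa(s') \geq \kappa(s) - C\varepsilon \, \frac{|s-s'|}{\sqrt{s}} - O(|s-s'|^2).\]
This holds on both sides of $s$. Hence $|\kappa'(s)| \leq C\varepsilon/\sqrt{s}$ wherever $\kappa$ is differentiable. Integration gives $|\kappa(\omega_\pm) - \kappa(\omega_*)| \leq C\varepsilon$. \qed \\

\textbf{Proof of Theorem \ref{eigenvalue.theorem}.}
Assume that $0 \leq \varphi \leq A$, where $A = \osc \varphi > 0$. With $\psi$ as in (\ref{psi}) and $i \geq 2$, let
\[\varphi_i = A \, \rmax \Big ( \frac{(1-\frac{1}{i}) \, \varphi + \frac{1}{i} \, \psi}{A},-2 \Big ), \qquad \omega_i = \omega + \ddb \varphi_i.\]
At each point, $\omega_i$ dominates a convex combination of $(1-\frac{1}{i}) \, \omega'$ and $\omega$. So $\omega_i$ is admissible. The function $\varphi_i$ is constant near $\Sigma$, and $\osc \varphi_i \leq 4A$. Lemma \ref{eigenvalue.special.case} gives $\kappa(\omega_i) \leq \kappa(\omega) + C\sqrt{A}$.

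The metrics $\omega_i$ converge smoothly to $\omega'$ on compact subsets of $N$. By the Stokes property, the supremum in (\ref{minmax}) may be taken over spaces which consist of exterior derivatives of test forms. For such a form $f$, we have $\|f\|_{\omega_i} \to \|f\|_{\omega'}$. Taking a weak limit of primitives shows that $[f]_{\omega'} \leq \liminf_i \, [f]_{\omega_i}$. The same holds if $f$ is replaced on the right by a convergent sequence in a fixed finite dimensional space. Therefore
\[\kappa(\omega') \leq \liminf_{i \to \infty} \kappa(\omega_i) \leq \kappa(\omega) + C\sqrt{A}.\]
The opposite inequality follows by symmetry. \qed

\section{Proof of Theorems \ref{main.theorem} and \ref{general.theorem}}

\label{proof.of.main.theorem}

Let $\omega = \omega_0 + \ddb u$ be admissible. Statement (i) is contained in Corollary \ref{global.stokes}.

Since $M$ is compact, the global sections of the fine complex $\LL_\omega$ form the domain of $d_{\max}$. Theorem \ref{local.theorem} therefore gives a canonical isomorphism $H_{(2)}^k \cong IH^k(M,\mathbb{C})$. These spaces have finite dimension, so $H_{(2)}^k \cong \mathcal{H}^k$. This is statement (ii).

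By Proposition \ref{kahler.identities}, the operator $\Delta$ commutes with $L$ and with the projections onto $(p,q)$-forms. Since $L^{n-k}$ is a bounded isomorphism from $k$-forms to $(2n-k)$-forms, statement (iii) follows.

Suppose next that $u$ is continuous and $\omega_0$-plurisubharmonic on $M$, and let $\varepsilon>0$. For $0<a<1$, the function $(1-a) \, u$ is strictly $\omega_0$-plurisubharmonic. By R.~Richberg's approximation theorem on complex spaces \cite{Richberg}, there is a smooth function $u_\varepsilon$ on $M$ such that $|u-u_\varepsilon| \leq \varepsilon$ and $\omega_0 + \ddb u_\varepsilon$ is a K\"ahler form on $M$. By Proposition \ref{compactness}, the eigenvalues of this metric tend to infinity. Theorem \ref{eigenvalue.theorem} then gives
\[\limsup_{j \to \infty} \lambda_{k,j}(\omega)^{-\frac{1}{2}} \leq C\sqrt{\varepsilon}.\]
Hence $\lambda_{k,j}(\omega) \to \infty$ for every $k$. So $\Delta$ has compact resolvent on exact forms and, by the Hodge star, on coexact forms. Its kernel has finite dimension by (ii). This proves (iv), and with it Theorem \ref{general.theorem}.

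A singular K\"ahler-Einstein metric on a klt pair has a bounded potential and is smooth on $M \setminus \Sigma$ (see \cite{EGZ}, \cite{BBEGZ}). It dominates a positive multiple of $\omega_0$ by \cite{CCHSTT}, Theorem 1.1. Its potential is continuous by \cite{Cho-Choi}; see also \cite{CCHSTT}, Section 2. Theorem \ref{main.theorem} is therefore a special case of Theorem \ref{general.theorem}.

\appendix

\section{A radial vector field}

\begin{proposition}
\label{auxiliary.result}
Let $M \subset \mathbb{C}^m$ be stratified as in Theorem \ref{lipschitz}, with $M^0 = \{0\}$. Near $0$, there is a stratified Lipschitz vector field $\xi$ on $M$ such that $\re \langle \xi(z),z \rangle = |z|^2$. Its flow at time $s$ preserves the strata, multiplies $|z|$ by $e^s$, and is bi-Lipschitz with constant $e^{C|s|}$.
\end{proposition}

\textbf{Proof.}
We construct such a field on $M^j$ by induction on $j$, starting from the zero field on $M^0$. We first claim that, for each $q \in M^j \setminus \{0\}$ near $0$, there is a stratified field $\xi_q$ on $M^j$ with
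\[\re \langle \xi_q(q),q \rangle \geq \tfrac{1}{2} \, |q|^2\]
and with Lipschitz constant independent of $q$. Note that stratified fields vanish at $0$, so $|\xi_q(z)| \leq C \, |z|$.

Extend the field already constructed on $M^{j-1}$ to $M^j$. If $\eta>0$ is small, this extension serves as $\xi_q$ whenever $\text{\rm dist}(q,M^{j-1}) \leq \eta \, |q|$. For any other point $q$, take the field which vanishes on $M^{j-1}$ and whose value at $q$ is the orthogonal projection of $q$ to $T_q M^j$. It has Lipschitz constant at most $\eta^{-1}$. By Whitney's condition (b), it satisfies the required inequality when $q$ is near $0$. Extending it to $M^j$ proves the claim.

It follows that $\re \langle \xi_q(z),z \rangle \geq \frac{1}{4} \, |z|^2$ on $B_{\eta' |q|}(q)$, for some fixed $\eta'>0$. Choose a family of these balls with bounded overlap, and a subordinate partition of unity $\chi_i$ on $M^j \setminus \{0\}$ with Lipschitz constants at most $C/|q_i|$. Put
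\[\xi' = \sum_i \chi_i \, \xi_{q_i}, \qquad \xi(z) = \frac{|z|^2}{\re \langle \xi'(z),z \rangle} \, \xi'(z).\]
The field $\xi$ is stratified, is bounded by $C \, |z|$, and is uniformly Lipschitz on the balls $B_{\eta' |q|}(q)$. So it is Lipschitz, which completes the induction.

Finally, extend $\xi$ to a Lipschitz field on $\mathbb{C}^m$. By uniqueness of integral curves, the flow preserves each skeleton, and hence each stratum. The remaining assertions follow from $\re \langle \xi(z),z \rangle = |z|^2$ and from Gronwall's inequality. \qed

\end{document}
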